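\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\bC{\mathbb{C}}
\newcommand\bN{\mathbb{N}}
\newcommand\bP{\mathbb{P}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cY{\mathcal{Y}}
\newcommand\ga{\mathfrak{a}}
\newcommand\gp{\mathfrak{p}}
\newcommand\gq{\mathfrak{q}}
\newcommand\bx{\mathbf{x}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}

\title[Mahler's theorem for logarithms]{Mahler's theorem on fractional parts for $\pi$ and for logarithms of algebraic numbers}
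\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\xi$ be a linear combination of logarithms of algebraic numbers with algebraic coefficients, for instance $\pi$ or $\log 2$. We prove that, for every linear recurrence sequence $(u_k)$ of algebraic numbers and every $\varepsilon>0$, the distance from $\xi u_k$ to the non-zero integers exceeds $e^{-\varepsilon k}$ for all large $k$. This extends theorems of Mahler and of Corvaja and Zannier from algebraic multipliers to these transcendental ones. We deduce results on the prime factors of $\lfloor \xi u_k\rfloor$ and on the convergents of $\xi$. The proof rests on a product inequality for linear forms in logarithms, which we obtain from an interpolation determinant.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\xi$ be a non-zero real number, let $(u_k)$ be a linear recurrence sequence of real algebraic numbers, and write $\|\cdot\|$ for the distance to the nearest integer. Can $\|\xi u_k\|$ be exponentially small for infinitely many $k$? Mahler \cite{Ma} deduced from Ridout's theorem that it cannot when $\xi$ is algebraic and $u_k=(3/2)^k$. Corvaja and Zannier \cite{CZ} treated the powers of any algebraic number, where Pisot numbers give exceptions, and Kulkarni, Mavraki and Nguyen \cite{KMN} treated general recurrences. Both papers use the Subspace Theorem, and so they need $\xi$ to be algebraic.

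For the classical transcendental constants, the best published bounds that we know come from irrationality measures. OpenAI \cite{OAI} recently proved that $\pi$ has irrationality exponent $2$. Liu, Jiang and Zhang \cite{LJZ} did the same for logarithms of rational numbers, and Chudnovsky \cite{C1} obtained the optimal exponent for linear forms in $1$ and such logarithms. For $\xi=\pi$ or $\log 2$, these theorems give $\|\xi(3/2)^k\|>6^{-k}e^{-\varepsilon k}$. The irrationality exponent alone cannot answer the question: the number $\xi=\sum_j 10^{-2^j}$ has bounded partial quotients \cite{Sh}, and yet $\|10^k\xi\|<2\cdot 10^{-k}$ whenever $k$ is a power of $2$.

We first answer the question for linear combinations of logarithms and all recurrences, and then describe the inequality behind the answer.

\subsection*{Fractional parts}

Call a complex number \emph{logarithmic} if it has the form
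$$\xi=\beta_1\lambda_1+\dots+\beta_n\lambda_n,$$
where the $\beta_l$ and the $e^{\lambda_l}$ are algebraic. Examples are $\pi$, $\log 2$, $\arctan 2$, and the values $L(1,\chi)$ for non-principal Dirichlet characters $\chi$. By Baker's theorem \cite[Theorem 2.2]{Ba}, a non-zero logarithmic number is transcendental. For a finite set $\Pi$ of primes and an integer $P\neq0$, let $[P]_\Pi$ be the largest positive divisor of $P$ composed of primes in $\Pi$.

\begin{thA}[= Theorem \ref{th:A}]
Let $\xi$ be a logarithmic number, $(u_k)$ a linear recurrence sequence of algebraic numbers, $\Pi$ a finite set of primes, and $\varepsilon>0$. For all large $k$ and all integers $P\neq 0$,
$$|\xi u_k-P|>[P]_\Pi\, e^{-\varepsilon k}.$$
\end{thA}

In particular, if $\xi$ is real and non-zero, then $\|\xi\vartheta^k\|^{1/k}\to1$ for every real algebraic $\vartheta>1$. Pisot numbers are no longer exceptional. The next theorem collects some arithmetic consequences. Part (ii) is an analogue of a theorem of Bugeaud and Nguyen \cite{BN} on algebraic numbers.

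\begin{thB}[= Theorem \ref{th:B}]
Let $\xi\neq0$ be a real logarithmic number. Let $(u_k)$ be a linear recurrence sequence of real algebraic numbers with $\liminf |u_k|^{1/k}>1$.
\begin{enumerate}
\item[(i)] The greatest prime factor of $\lfloor \xi u_k\rfloor$ tends to infinity.
\item[(ii)] Only finitely many $|u_k|$ are denominators of convergents of $\xi$.
\item[(iii)] For every finitely generated subgroup $\Gamma$ of $\overline{\bQ}^\times$ and every $\varepsilon>0$, there is $c>0$ such that $|\xi-\gamma|\geq cH(\gamma)^{-\varepsilon}$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{thB}

For example, (iii) gives $|b_1\log 2+b_2\log 3-\log\log 2|>e^{-\varepsilon B}$ for integers $b_1,b_2$ with $B=\max(|b_1|,|b_2|)$ large. Like Mahler's theorem, these results are ineffective. They do not cover non-linear expressions such as $\pi^2$.

\subsection*{A product inequality}

Let $F$ be a number field with $r$ archimedean places, and let $S$ be a finite set of places containing them. For each archimedean $v$, let $\lambda_{v,1},\dots,\lambda_{v,n}$ be rational multiples of logarithms of elements of $\iota_v(F^\times)$. For finite $v\in S$ put $\lambda_{v,l}=0$. Set
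$$L_v(x)=x_0-\lambda_{v,1}x_1-\dots-\lambda_{v,n}x_n .$$
The following inequality takes the place of the Subspace Theorem.

\begin{thC}[= Theorem \ref{th:C}]
For every $\varepsilon>0$ there is $c>0$ such that
$$\prod_{v\in S}|L_v(x)|_v^{d_v}\cdot\prod_{l=1}^n N_S(x_l)^{r+1}\geq c\,H(x)^{-\varepsilon}$$
for all $x=(x_0,\dots,x_n)$ whose coordinates are non-zero $S$-integers.
\end{thC}

In the applications $x_1,\dots,x_n$ are nearly $S$-units, so the size of the exponent $r+1$ does not matter.

The proof uses an interpolation determinant, in the sense of Laurent \cite{Lau}, attached to $m$ solutions of rapidly increasing heights. This method of separated weights is due to OpenAI \cite{OAI}. We take from it the derivation of an interpolation theorem from an inequality for curves, the truncation of the logarithm, and the count of coinciding Taylor coefficients. Several torus variables, with slopes in general position, appear in \cite{C1}. Several centres above one point of the torus are allowed in \cite{LJZ}, and the idea of enlarging the set of centres to serve all complex embeddings comes from \cite{C2,CC}. Section \ref{sec:interp} proves the version of the interpolation theorem that we need.

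The additional step is in Section \ref{sec:ineq}. We take a product set of centres and regard the determinant as a polynomial in the coordinates of the $m$ solutions. We show that it behaves like Schmidt's auxiliary polynomial \cite{Sch}: all its monomials have nearly the same weighted degree in each coordinate. This supplies estimates at the finite places, where no logarithm is available. At an archimedean place the same property holds for the coordinates $L_v(x),x_1,\dots,x_n$, apart from monomials with very small coefficients. The product formula then gives Theorem C. Theorems A and B are deduced in Section \ref{sec:appl}.

\subsection*{Notations}

\textit{Places and heights:} We view $\overline\bQ$ inside $\bC$. For a place $v$ of $F$, the absolute value $|\cdot|_v$ extends the usual one on $\bQ_v$, and $d_v=[F_v:\bQ_v]/[F:\bQ]$. If $v$ is archimedean, we fix an embedding $\iota_v:F\to\bC$ inducing it, and we evaluate $L_v$ through $\iota_v$. We put $H(x)=\prod_v\max(1,|x_0|_v,\dots,|x_n|_v)^{d_v}$ and $h=\log H$. For $a\in F$ we put $N_S(a)=\prod_{v\in S}|a|_v^{d_v}$. This is at least $1$ for a non-zero $S$-integer, and equal to $1$ for an $S$-unit.

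\textit{Multi-indices:} The set $\bN$ contains $0$. For a multi-index $b$, we write $|b|=\sum b_i$ and $w\cdot b=\sum w_ib_i$. The coefficient of $z^st^b$ in a power series $f$ is $[z^st^b]f$. The sum of the absolute values of the coefficients of a complex polynomial $f$ is $\|f\|_1$.

\section{Interpolation with separated weights}\label{sec:interp}

\subsection{Setting and statement}

Fix positive integers $n$, $m$, $K$, $w_1,\dots,w_m$ and rational numbers $\sigma,\theta\in(0,1)$. Fix complex numbers $x_{il}$ for $1\leq i\leq m$ and $1\leq l\leq n$. Put $N=m+n$ and $G=(\bC^\times)^n\times\bC^m$, with coordinates $Y_1,\dots,Y_n,X_1,\dots,X_m$.

The \emph{degree} of a monomial $Y^gX^a$ of $\bC[Y,X]$ is $K|g|+w\cdot a$. At a point $(y,\chi)\in G$ we use the local coordinates $(z,t)$ given by
\begin{equation}\label{eq:chart}
Y_l=y_le^{z_l},\qquad X_i=\chi_i+\sum_{l=1}^n x_{il}z_l+t_i .
\end{equation}
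The \emph{weight} of $z^st^b$ is $|s|+w\cdot b/\theta$. The \emph{order} of a polynomial at the point is the least weight in its expansion. Its \emph{$T$-jet} is the family of its coefficients of weight less than $T$.

\begin{theorem}\label{th:interp}
Let $\Sigma\subset G$ be finite and non-empty. Assume that:
\begin{itemize}
\item[\textbf{(vol)}] $(1+2\sigma)^N\,\#\Sigma\cdot K^n\theta^m<1$;
\item[\textbf{(tor)}] $K>\bigl(4n^2N/(\sigma\theta)\bigr)^{2n}$;
\item[\textbf{(sep)}] $w_i>\bigl(N^3/(\sigma\theta)\bigr)^Nw_1\cdots w_{i-1}$ for all $i$;
\item[\textbf{(gen)}] the vectors $(x_{i1},\dots,x_{in})$ are non-zero, and no non-zero $\nu\in\bZ^n$ satisfies $\sum_l\nu_lx_{il}=0$ for $n$ distinct values of $i$;
\item[\textbf{(fib)}] two distinct points of $\Sigma$ with the same $Y$-coordinates differ in every coordinate $X_i$.
\end{itemize}
Then, for arbitrarily large integers $T$, the polynomials of degree at most $T$ realize every family of $T$-jets at the points of $\Sigma$.
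\end{theorem}

We keep these hypotheses until the end of the section. Note that \textbf{(vol)} implies $(1+\sigma)\theta<1$.

\subsection{A multiplicity estimate}

Consider the commuting vector fields
$$\partial_i=\frac{\partial}{\partial X_i},\qquad D_l=Y_l\frac{\partial}{\partial Y_l}+\sum_i x_{il}\partial_i .$$
In every chart \eqref{eq:chart} they are $\partial/\partial t_i$ and $\partial/\partial z_l$. They do not increase degrees. We give them the weights $V(D_l)=1$ and $V(\partial_i)=w_i/\theta$. To the coordinate vector fields we give the weights $W(\partial/\partial Y_l)=K$ and $W(\partial_i)=w_i$.

Let $f\neq0$ be a polynomial of degree at most $T$. For $0\leq k\leq N$, let $\ga_k\subset\bC[G]$ be the ideal generated by the derivatives $D^s\partial^bf$ with $|s|+w\cdot b/\theta\leq k\sigma T/N$. Suppose that $Z$ is an irreducible component of the zero set of $\ga_k$ on which $\ga_{k+1}$ vanishes. Let $c\geq1$ be its codimension and $\cN$ its normal space at the generic point. The next lemma is the usual comparison of a multiplicity with B\'ezout's bound, as in \cite{Ph,Fa}.

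\begin{lemma}\label{lem:mult}
Let $A\subset\{\partial/\partial Y_l,\partial_i\}$ and $B\subset\{D_l,\partial_i\}$ each map to a basis of $\cN$. Then
$$\prod_{\delta\in A}W(\delta)\leq(c^2N/\sigma)^c\prod_{\delta\in B}V(\delta).$$
\end{lemma}

\begin{proof}
Let $(\cO,\gp)$ be the local ring of $G$ along $Z$. We bound the length of $\cO/\ga_k\cO$ from both sides.

The coordinates not belonging to $A$ form a transcendence basis of $\bC(Z)$. Over the field that they generate, $Z$ is therefore an isolated zero of $\ga_k$ in the $c$ remaining coordinates. It is still an isolated zero of $c$ general linear combinations of the generators. These have partial degree at most $T/W(\delta)$ in the coordinate belonging to $\delta\in A$. By B\'ezout's inequality on $(\bP^1)^c$, the length is at most $c!\prod_{A}T/W(\delta)$.

Write $B=\{\delta_1,\dots,\delta_c\}$ and choose $f_1,\dots,f_c\in\gp$ such that $(\delta_if_j)$ is the identity matrix modulo $\gp$. List the $e\in\bN^c$ with $e_i\leq\sigma T/(cNV(\delta_i))$ for all $i$ as $e(1),\dots,e(J)$, in non-decreasing order of $|e|$. By Leibniz's rule,
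$$\gq_j=\{\varphi\in\cO:\ \delta^{e(1)}\varphi,\dots,\delta^{e(j)}\varphi\in\gp\}$$
is an ideal. It contains $\ga_k$, because $\ga_{k+1}\subset\gp$. Moreover $\prod_i f_i^{e(j)_i}$ lies in $\gq_{j-1}$ but not in $\gq_j$, where $\gq_0=\cO$. The length is thus at least $J\geq\prod_B\sigma T/(cNV(\delta))$. The two bounds give the lemma.
\end{proof}

\begin{lemma}\label{lem:const}
All the $Y_l$, and at least one of the $X_i$, are constant on $Z$.
\end{lemma}

\begin{proof}
Let $\cN_{\geq i}\subset\cN$ be the span of $\partial_i,\dots,\partial_m$, and let $\cN_{<i}$ be the span of $D_1,\dots,D_n,\partial_1,\dots,\partial_{i-1}$. Their sum is $\cN$. Extract bases $A$ and $B$ of $\cN$ from the lists
$$(\partial_m,\dots,\partial_1,\partial/\partial Y_1,\dots,\partial/\partial Y_n)\quad\text{and}\quad(D_1,\dots,D_n,\partial_1,\dots,\partial_m)$$
respectively, by keeping each vector that is independent of the preceding ones. The number of $j\geq i$ with $\partial_j\in A$ is $\dim\cN_{\geq i}$. The corresponding number for $B$ is $c-\dim\cN_{<i}$, which is at most $\dim\cN_{\geq i}$.

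Suppose that these two numbers differ for some $i$, and take the largest such $i$. Then $A$ and $B$ contain the same $\partial_j$ with $j>i$, while $\partial_i$ belongs to $A$ only. Lemma \ref{lem:mult} gives $w_i\leq(N^3/\sigma)^N\theta^{-m}w_1\cdots w_{i-1}$, contrary to \textbf{(sep)}. Hence $\cN=\cN_{<i}\oplus\cN_{\geq i}$ for all $i$, and
$$I:=\{i:\partial_i\in A\}=\{i:\partial_i\in B\}.$$

Let $\sum\nu_lD_l+\sum\mu_j\partial_j$ be tangent to $Z$ at its generic point. The direct sum decompositions for $i$ and $i+1$ show that $\mu_i\partial_i=0$ in $\cN$. So $\mu_i=0$ for $i\in I$, that is,
$$dX_i=\sum_l x_{il}\,\frac{dY_l}{Y_l}\quad\text{on }Z,\qquad i\in I.$$
Work on a normal projective model of $Z$. The right side has at most simple poles, whereas a pole of $X_i$ would give a pole of $dX_i$ of order at least $2$. Thus $X_i$ is constant and both sides vanish. Taking residues, we get $\sum_lx_{il}\ord_EY_l=0$ for every prime divisor $E$ and every $i\in I$. If $\#I\geq n$, then \textbf{(gen)} shows that the $Y_l$ have no zeros or poles, and the lemma follows.

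Suppose finally that $\#I<n$, so that $c\leq n+\#I<2n$. We have $c>\#I$. This is clear if $I$ is empty. Otherwise the forms $dX_i$ for $i\in I$, together with one non-zero form $\sum_l x_{il}\,dY_l/Y_l$, all vanish on $Z$. Lemma \ref{lem:mult} now gives
$$K\leq K^{c-\#I}\leq(c^2N/\sigma)^c\,\theta^{-\#I},$$
contrary to \textbf{(tor)}.
\end{proof}

\subsection{The inequality for curves}

Let $\bP\supset G$ be the weighted projective space with weights $1,K,\dots,K,w_1,\dots,w_m$. Choose a common multiple $T_0$ of these weights such that every $T_0\theta/w_i$ is an integer. Then $\cA=\cO_{\bP}(T_0)$ is an ample line bundle, and the sections of $\cA^{k}$ are the polynomials of degree at most $kT_0$.

For an irreducible curve $C\subset\bP$, put $\deg C=(\cA\cdot C)/T_0$. For a point $p$ of its normalization lying above $\Sigma$, put
$$\mu_p=\min_{l,i}\bigl(\ord_pz_l,\ \theta\,\ord_p(t_i)/w_i\bigr),$$
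and let $\mu(C)=\sum_p\mu_p$. Suppose that a polynomial of degree at most $T$ has order at least $T'$ at every point of $\Sigma\cap C$ and does not vanish identically on $C$. Counting the zeros of its $T_0$-th power gives
\begin{equation}\label{eq:zeros}
T'\mu(C)\leq T\deg C.
\end{equation}

\begin{proposition}\label{prop:curve}
Every irreducible curve $C\subset\bP$ satisfies $(1+\sigma)\mu(C)\leq\deg C$.
\end{proposition}

\begin{proof}
Suppose that $C$ does not. Then it meets $\Sigma$. As $T\to\infty$, the number of monomials of degree at most $T$, and the number of coefficients of weight less than $(1+2\sigma)T$ at the points of $\Sigma$, are asymptotic to
$$\frac{T^N}{N!\,K^n\prod w_i}\qquad\text{and}\qquad\frac{\#\Sigma\,(1+2\sigma)^NT^N\theta^m}{N!\,\prod w_i}.$$
By \textbf{(vol)}, for large $T$ there is $f\neq0$ of degree at most $T$ and of order at least $(1+2\sigma)T$ on $\Sigma$. The generators of $\ga_N$ have order at least $(1+\sigma)T$ on $\Sigma$, so they vanish on $C$ by \eqref{eq:zeros}.

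Choose irreducible components $Z_k$ of the zero sets of the $\ga_k$ such that
$$C\cap G\subset Z_N\subset\dots\subset Z_0\neq G.$$
For reasons of dimension, two consecutive ones coincide. By Lemma \ref{lem:const}, all the $Y_l$ and some $X_i$ are constant on $C$. By \textbf{(fib)}, $C$ contains exactly one point $(y,\chi)$ of $\Sigma$. Choose $j$ such that $X_j$ is not constant on $C$. Since $z=0$ on $C$, we have $t_j=X_j-\chi_j$ there. Counting the zeros of this polynomial of degree $w_j$ gives $\mu(C)w_j/\theta\leq w_j\deg C$. As $(1+\sigma)\theta<1$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:interp}]
Let $\cI\subset\cO_\bP$ be the ideal cosupported on $\Sigma$ whose completion at each point of $\Sigma$ is generated by the $z_l^{T_0}$ and the $t_i^{T_0\theta/w_i}$. Let $\varpi:\bP'\to\bP$ be its blow-up and $E$ the exceptional divisor. The strict transform of a curve $C$ has intersection number $T_0\mu(C)$ with $E$, and $-E$ is relatively ample. By Proposition \ref{prop:curve}, $\varpi^*\cA-(1+\sigma)E$ is nef. Since $\varpi^*\cA-\eta E$ is ample for small $\eta>0$, the intermediate class $\varpi^*\cA-E$ is ample.

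For large $k$ we have $\varpi_*\cO(-kE)=\cI^k$, and the higher direct images vanish \cite[Lemma 5.4.24]{Laz}. Serre vanishing therefore gives $H^1(\bP,\cA^k\otimes\cI^k)=0$ for large $k$. So the polynomials of degree at most $kT_0$ map onto $\cO_\bP/\cI^k$. Every element of $\cI^k$ has order at least $kT_0$ on $\Sigma$, and the theorem holds with $T=kT_0$.
\end{proof}

\section{The product inequality}\label{sec:ineq}

\subsection{Statement and first reductions}

We keep the data $F$, $r$, $S$, $\lambda_{v,l}$ and $L_v$ of the introduction, and we put
$$\Phi(x)=\prod_{v\in S}|L_v(x)|_v^{d_v}\cdot\prod_{l=1}^nN_S(x_l)^{r+1}.$$

\begin{theorem}\label{th:C}
For every $\varepsilon>0$ there is $c>0$ such that $\Phi(x)\geq cH(x)^{-\varepsilon}$ for all $x\in(\cO_S\smallsetminus\{0\})^{n+1}$.
\end{theorem}

The proof occupies the whole section, and goes by induction on $n$. For $n=0$ we have $\Phi(x)=N_S(x_0)\geq1$. Let $n\geq1$, and suppose that $\Phi(x)H(x)^\varepsilon\to0$ along a sequence of points. Since $x_0\neq 0$, Baker's theorem gives $\Phi(x)>0$. Hence $H(x)\to\infty$, by Northcott's theorem.

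Multiplying $x_0$ and all the $\lambda_{v,l}$ by a fixed positive integer changes $\Phi$ and $H$ by bounded factors. We may thus assume that $e^{\lambda_{v,l}}=\iota_v(\alpha_{v,l})$ with $\alpha_{v,l}\in F^\times$ for all archimedean $v$. Enlarging $S$ can only decrease $\Phi$, so we may assume that the $\alpha_{v,l}$ are $S$-units.

\begin{lemma}\label{lem:hyp}
For each non-zero $\nu\in\bQ^n$, only finitely many terms of the sequence satisfy $\nu_1x_1+\dots+\nu_nx_n=0$.
\end{lemma}

\begin{proof}
Say that $\nu_n\neq0$. On this hyperplane,
$$L_v(x)=x_0-\sum_{l<n}(\lambda_{v,l}-\nu_l\lambda_{v,n}/\nu_n)x_l.$$
Moreover $N_S(x_n)\geq1$ and $H(x_0,\dots,x_{n-1})\leq H(x)$. By the induction hypothesis, $\Phi(x)H(x)^\varepsilon$ is bounded below there by a positive constant.
\end{proof}

We have $\bigl|\log|x_l|_v\bigr|\leq[F:\bQ]\,h(x)$ for all $l$ and $v$. After passing to a subsequence, we may assume that $\log|x_l|_v/h(x)$ tends to a real number $c_{v,l}$ for $l\geq1$ and $v\in S$. We may also assume that $\log|L_v(x)|_v/h(x)$ tends to a limit $c_{v,0}\in[-\infty,\infty)$. If this limit is $-\infty$, we take for $c_{v,0}$ a sufficiently negative real number instead. In all cases we obtain
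\begin{equation}\label{eq:c}
\sum_{v\in S}d_vc_{v,l}\geq0\quad(1\leq l\leq n),\qquad\sum_{v\in S}d_v\Bigl(c_{v,0}+(r+1)\sum_{l=1}^nc_{v,l}\Bigr)\leq-\varepsilon.
\end{equation}

From now on, the constants $C_1,C_2,\dots$ and those implied by $O(\cdot)$ depend only on $F$, $S$, $n$, the $\lambda_{v,l}$ and the $c_{v,l}$. We shall choose, in this order, a small number $\kappa\in(0,1/2)$, a large number $\Omega\geq 1$, a large integer $m$, then $m$ terms of the sequence, and finally a large integer $T$. Each choice may depend on the earlier ones.

\subsection{Construction of the determinant}

Put $K=\lceil e^{\kappa m}\rceil$ and
$$\cY_l=\Bigl\{\prod_{v\mid\infty}\alpha_{v,l}^{k_v}:\ 0\leq k_v<K\Bigr\},\qquad\cY=\cY_1\times\dots\times\cY_n .$$
Define
$$\kappa_0=\frac{\log K}{m},\qquad\kappa_l=\frac{\log(K\,\#\cY_l)}{m}\quad(1\leq l\leq n).$$
For large $m$ we have $\kappa\leq\kappa_0\leq2\kappa$ and $\kappa_0\leq\kappa_l\leq(r+1)\kappa_0$. Choose rational numbers $\theta,\sigma\in(0,1)$, with $\sigma$ depending only on $\kappa$, such that
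\begin{equation}\label{eq:theta}
\kappa^2\leq\log(1/\theta)-\sum_{l=0}^n\kappa_l\leq2\kappa^2,\qquad(1+2\sigma)^2<e^{\kappa^2}.
\end{equation}
Since $K$ grows exponentially with $m$ and $1/\theta=O(1)$, condition \textbf{(tor)} holds for large $m$.

Next choose terms $x^{(i)}=(x_{i0},\dots,x_{in})$ of the sequence, for $i=1,\dots,m$ in turn, and put $w_i=\lfloor h(x^{(i)})/\Omega\rfloor$. By going far enough along the sequence at each step, we ensure \textbf{(sep)}, the inequality $w_i\geq K$, and the bounds
\begin{equation}\label{eq:size}
|L_v(x^{(i)})|_v\leq e^{\Omega w_i(c_{v,0}+\kappa)},\qquad|x_{il}|_v\leq e^{\Omega w_i(c_{v,l}+\kappa)}\qquad(v\in S,\ l\geq1).
\end{equation}
We can also ensure \textbf{(gen)}. For $J\subset\{1,\dots,i-1\}$, let $E_J$ be the space of $\nu\in\bQ^n$ with $\sum_l\nu_lx_{jl}=0$ for all $j\in J$. Pick a non-zero vector in each non-zero $E_J$. By Lemma \ref{lem:hyp}, we may take $x^{(i)}$ outside the corresponding hyperplanes. Then $\dim E_J\leq\max(0,n-\#J)$ for all $J\subset\{1,\dots,m\}$.

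Our set of centres is the product
$$\Sigma=\{(y,\,jx_{10},\dots,jx_{m0}):\ y\in\cY,\ 0\leq j<K\}.$$
It satisfies \textbf{(fib)} because no $x_{i0}$ is zero. We have $\#\Sigma\cdot K^n=\exp(m\sum_l\kappa_l)$, so \textbf{(vol)} follows from \eqref{eq:theta} once $m\geq n$.

Take a large $T$ as in Theorem \ref{th:interp}, applied through any complex embedding of $F$. Call a \emph{row} a tuple $\rho=(y,j,s,b)$ with $y\in\cY$, $0\leq j<K$ and $|s|+w\cdot b/\theta<T$. Let $M$ be the number of rows. Counting lattice points in a simplex gives, as $T\to\infty$,
\begin{equation}\label{eq:M}
M\sim\frac{\#\Sigma\cdot T^{m+n}\theta^m}{(m+n)!\,\prod w_i},\qquad\frac1{MT}\sum_\rho w\cdot b_\rho\longrightarrow\frac{\theta m}{m+n+1}.
\end{equation}
Let $\bx_{il}$, for $1\leq i\leq m$ and $0\leq l\leq n$, be indeterminates. To a row $\rho$ and a monomial $Y^gX^a$ of degree at most $T$ we attach the entry
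\begin{equation}\label{eq:entry}
[z^st^b]\ y^ge^{g\cdot z}\prod_{i=1}^m\Bigl(j\bx_{i0}+\sum_{l=1}^n\bx_{il}z_l+t_i\Bigr)^{a_i}\ \in F[\bx].
\end{equation}
By Theorem \ref{th:interp}, we can choose $M$ monomials, called the \emph{columns}, so that the resulting determinant $\Delta\in F[\bx]$ takes a non-zero value $\Delta_0$ at $\bx_{il}=x_{il}$. Every column satisfies $|g|\leq T/K$ and $|a|\leq T/K$.

\subsection{Denominators}

\begin{lemma}\label{lem:den}
There is a positive integer $\cD\leq e^{O(MT)}$ with the following property. At a finite place $v$, the coefficients of $\cD\Delta$ have absolute value at most $1$ if $v\notin S$, and at most $e^{O(MT)}$ if $v\in S$.
\end{lemma}

\begin{proof}
Let $\Lambda_i(\tau)$ be the sum of the terms of degree at most $w_i/\theta$ in the series $\log(1+\tau)$. Put
$$\tau_l=e^{z_l}-1,\qquad t_i'=t_i+\sum_l\bx_{il}\bigl(z_l-\Lambda_i(\tau_l)\bigr).$$
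This changes each local coordinate by terms of strictly larger weight, so it acts on $T$-jets with determinant $1$. Hence $\Delta$ is also the determinant with entries
$$[\tau^st'^{\,b}]\ y^g(1+\tau)^g\prod_i\Bigl(j\bx_{i0}+\sum_l\bx_{il}\Lambda_i(\tau_l)+t_i'\Bigr)^{a_i}.$$
Multiply the column $Y^gX^a$ by $\prod_i\lcm(1,\dots,\lfloor w_i/\theta\rfloor)^{a_i}$, which is at most $3^{T/\theta}$. Let $\cD$ be the product of these $M$ factors. Each entry now lies in $y^g\bZ[\bx]$. The number $y^g$ is an $S$-unit, and $\log|y^g|_v=O(K|g|)=O(T)$ for $v\in S$.
\end{proof}

\subsection{The monomials of the determinant}

We shall expand each row of the matrix in terms of a smaller family of vectors. A determinant with two equal rows vanishes, so most of the vectors that contribute must have a large index. The next lemma makes this precise.

\begin{lemma}\label{lem:count}
Let $0\leq l\leq n$, and let $\cE$ be a set with $\#\cE\leq(2mT)^n\,\#\Sigma\cdot e^{-m\kappa_l}$. Attach an index $b'_\rho\in\bN^m$ to each row, and a label $\eta_\rho\in\cE$ to at least $(1-\kappa^2)M$ of the rows. Suppose that the pairs $(\eta_\rho,b'_\rho)$ are distinct. Then
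$$\frac1{MT}\sum_\rho w\cdot(b'_\rho-b_\rho)\geq\kappa_l-C_1\kappa^2 .$$
\end{lemma}

\begin{proof}
Put $A=\theta e^{\kappa_l-\kappa^2}$. The number of $b'\in\bN^m$ with $w\cdot b'\leq AT$ is asymptotic to $(AT)^m/(m!\prod w_i)$. By \eqref{eq:M}, for large $T$ the number of pairs $(\eta,b')\in\cE\times\bN^m$ with $w\cdot b'\leq AT$ is at most
$$2\bigl(2m(m+n)\bigr)^ne^{-m\kappa^2}M.$$
This is at most $\kappa^2M$ for large $m$. So at least $(1-2\kappa^2)M$ rows have $w\cdot b'_\rho>AT$, while every row has $w\cdot b_\rho<\theta T$. The average in question is therefore at least $(1-2\kappa^2)A-\theta$. Since $\theta=1+O(\kappa)$ and $\kappa_l=O(\kappa)$, this equals $\kappa_l+O(\kappa^2)$.
\end{proof}

Fix $v\in S$ and write $\lambda_l=\lambda_{v,l}$. Embed $F$ in $\bC$ by $\iota_v$ if $v$ is archimedean, and in any way if $v$ is finite. Put $\ell_i=\bx_{i0}-\sum_l\lambda_l\bx_{il}$, and write $\Delta$ as a polynomial in the $\ell_i$ and the $\bx_{il}$ with $l\geq1$. Norms are taken in these variables. The $i$-th factor in \eqref{eq:entry} becomes a power of
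\begin{equation}\label{eq:X}
j\ell_i+\sum_{l=1}^n\bx_{il}(z_l+j\lambda_l)+t_i .
\end{equation}
For a monomial $\prod_i\ell_i^{\mu_{i0}}\prod_{i,\,l\geq1}\bx_{il}^{\mu_{il}}$, put
$$\delta_l=\frac1{MT}\sum_iw_i\mu_{il}\qquad(0\leq l\leq n).$$
We call the monomial \emph{deficient} if $\delta_0<\kappa_0-C_1\kappa^2$.

\begin{proposition}\label{prop:shape}
The polynomial $\Delta$ has the following properties.
\begin{enumerate}
\item[(i)] Every monomial of $\Delta$ satisfies $\sum_{l=0}^n\delta_l\leq\sum_{l=0}^n\kappa_l+O(\kappa^2)$.
\item[(ii)] Every monomial of $\Delta$ satisfies $\delta_l\geq\kappa_l-C_1\kappa^2$ for $1\leq l\leq n$.
\item[(iii)] We have $\|\Delta\|_1\leq e^{C_2MT}$, and the sum of the deficient terms of $\Delta$ has norm at most $e^{(C_2-\kappa^2m)MT}$.
\item[(iv)] If $v$ is finite, then $\Delta$ has no deficient monomial.
\end{enumerate}
\end{proposition}

\begin{proof}
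(i) The entry \eqref{eq:entry} is homogeneous of degree $a_i-b_i$ in the variables with first index $i$. Every column has $w\cdot a\leq T$. By \eqref{eq:M}, we get
$$\sum_l\delta_l\leq1-\frac{\theta m}{m+n+1}+o(1)\qquad(T\to\infty).$$
For $m\geq\kappa^{-2}$ and large $T$, the claim follows from \eqref{eq:theta}.

(ii) Fix $l\geq1$. Let a hat denote the omission of the $l$-th coordinate, and put $\bx_{\bullet l}=(\bx_{il})_i$. Write a column as $Q=\sum_{k\leq T/K}Y_l^kQ_k(\hat Y,X)$, and define
$$\Psi(k,j,\hat y,\hat s,b';Q)=[\hat z^{\hat s}t^{b'}]\ Q_k\Bigl(\hat ye^{\hat z},\ \bigl(j\ell_i+\textstyle\sum_{l'\neq l}\bx_{il'}(z_{l'}+j\lambda_{l'})+t_i\bigr)_i\Bigr).$$
This does not involve $\bx_{\bullet l}$. By \eqref{eq:X} and Taylor's formula, the entry in row $(y,j,s,b)$ and column $Q$ equals
$$\sum_{k}\sum_{b'\geq b}\binom{b'}{b}\bx_{\bullet l}^{\,b'-b}\Bigl([z_l^{s_l}]\,y_l^ke^{kz_l}(z_l+j\lambda_l)^{|b'-b|}\Bigr)\Psi(k,j,\hat y,\hat s,b';Q).$$
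Only the last factor depends on the column. Expand $\Delta$ by multilinearity in the rows. A term can be non-zero only if its $M$ tuples $(k,j,\hat y,\hat s,b')$ are distinct. All its monomials satisfy $MT\delta_l=\sum_\rho w\cdot(b'_\rho-b_\rho)$. The number of labels $(k,j,\hat y,\hat s)$ is at most
$$\Bigl(\frac TK+1\Bigr)\frac{\#\Sigma}{\#\cY_l}\,T^{n-1}\leq2T^n\,\#\Sigma\cdot e^{-m\kappa_l},$$
so Lemma \ref{lem:count} applies.

(iii) Put $\zeta=z+j\lambda$ and $y'=ye^{-j\lambda}$, so that $ye^z=y'e^\zeta$. Define
$$\Psi_0(y',s',b';Q)=[\zeta^{s'}t^{b'}]\ Q\Bigl(y'e^\zeta,\ \bigl(\textstyle\sum_l\bx_{il}\zeta_l+t_i\bigr)_i\Bigr).$$
This does not involve the $\ell_i$. The functions concerned are entire, so the entry in row $(y,j,s,b)$ and column $Q$ equals
\begin{equation}\label{eq:expand}
\sum_{s'\geq s}\ \sum_{\substack{b'\geq b\\ w\cdot b'\leq T}}\binom{s'}{s}(j\lambda)^{s'-s}\binom{b'}{b}(j\ell)^{b'-b}\,\Psi_0(y',s',b';Q).
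\end{equation}

Let $R=K\max(1,|\lambda_1|,\dots,|\lambda_n|)$. The factor in front of $\Psi_0$ has norm at most $R^{|s'|}K^{|b'|}$, and $K^{|b'|}\leq K^{T/K}\leq e^T$. For $Q=Y^gX^a$, we majorize the series defining $\Psi_0$ by setting $\zeta_l=e^2R$ and $\bx_{il}=t_i=1$. This gives
$$\|\Psi_0\|_1\leq(e^2R)^{-|s'|}\,|y'^g|\,\exp(e^2R|g|)\,(1+ne^2R)^{|a|}\leq(e^2R)^{-|s'|}e^{O(T)},$$
because $R$ and the $\log|y'_l|$ are $O(K)$, while $|g|,|a|\leq T/K$. Each term of \eqref{eq:expand} thus has norm at most $e^{O(T)-2|s'|}$.

Expand $\Delta$ by multilinearity using \eqref{eq:expand}. There are at most $(T+1)^m$ indices $b'$, and $\sum_{s'}e^{-|s'|}\leq2^n$. For any $U\geq0$, the terms with $\sum_\rho|s'_\rho|\geq U$ therefore have total norm at most
\begin{equation}\label{eq:tail}
M!\,\bigl(2^n(T+1)^me^{O(T)}\bigr)^Me^{-U}\leq e^{C_2MT-U}
\end{equation}
for large $T$. Taking $U=0$ gives the bound for $\|\Delta\|_1$.

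In a non-zero term the triples $(y'_\rho,s'_\rho,b'_\rho)$ are distinct, and all its monomials satisfy $MT\delta_0=\sum_\rho w\cdot(b'_\rho-b_\rho)$. By the definition of $\cY_l$, each $y'_l$ lies in $\cY_l\cup e^{-K\lambda_l}\cY_l$. This is the step that uses the algebraicity of $e^{\lambda_l}$. The number of labels $(y',s')$ with $|s'|<mT$ is therefore at most
$$2^n\,\#\cY\,(mT)^n=(2mT)^n\,\#\Sigma\cdot e^{-m\kappa_0}.$$
By Lemma \ref{lem:count}, a term can contain a deficient monomial only if more than $\kappa^2M$ rows have $|s'_\rho|\geq mT$. We conclude by \eqref{eq:tail} with $U=\kappa^2mMT$.

(iv) Here $\lambda=0$, so only $s'=s$ occurs in \eqref{eq:expand}. No row has $|s'_\rho|\geq mT$, and the last argument shows that no deficient monomial occurs.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Let $v\in S$. By Proposition \ref{prop:shape} (i) and (ii), a monomial of $\Delta$ that is not deficient satisfies $\delta_l=\kappa_l+O(\kappa^2)$ for all $0\leq l\leq n$. By \eqref{eq:size}, its absolute value at the chosen points is at most
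$$\exp\Bigl(\Omega MT\sum_{l=0}^n\delta_l(c_{v,l}+\kappa)\Bigr)\leq\exp\Bigl(\Omega MT\Bigl(\sum_{l=0}^n\kappa_lc_{v,l}+O(\kappa^2)\Bigr)\Bigr).$$
By (i), every monomial of $\Delta$ has absolute value at most $e^{O(\Omega MT)}$ at these points.

Suppose that $v$ is archimedean. By (iii), the deficient terms contribute at most $\exp\bigl((O(\Omega)-\kappa^2m)MT\bigr)$ to $|\Delta_0|_v$. When $m$ is large in terms of $\kappa$ and $\Omega$, this is smaller than the bound just displayed. Hence
$$\frac{\log|\Delta_0|_v}{MT}\leq\Omega\Bigl(\sum_{l=0}^n\kappa_lc_{v,l}+O(\kappa^2)\Bigr)+O(1).$$
If $v\in S$ is finite, then (iv) and Lemma \ref{lem:den} give the same inequality with $\cD\Delta_0$ in place of $\Delta_0$. If $v\notin S$, then $|\cD\Delta_0|_v\leq1$. Since $\log\cD=O(MT)$, the product formula for $\cD\Delta_0\neq0$ yields
$$0\leq\Omega\Bigl(\sum_{l=0}^n\kappa_l\sum_{v\in S}d_vc_{v,l}+C_3\kappa^2\Bigr)+C_4 .$$
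By \eqref{eq:c} and the inequalities $\kappa_l\leq(r+1)\kappa_0$, the double sum is at most $-\varepsilon\kappa_0\leq-\varepsilon\kappa$. We reach a contradiction by choosing at the outset $\kappa<\varepsilon/(2C_3)$ and then $\Omega>2C_4/(\varepsilon\kappa)$.
\end{proof}

\section{Applications to recurrence sequences}\label{sec:appl}

\subsection{Distance to the integers}

As in \cite{CZ}, we use all the conjugates of the terms of the recurrence as coordinates. The same small quantity is then seen at every archimedean place.

\begin{theorem}\label{th:A}
Let $\xi$ be a logarithmic number, $(u_k)$ a linear recurrence sequence of algebraic numbers, $\Pi$ a finite set of primes, and $\varepsilon>0$. Then $|\xi u_k-P|>[P]_\Pi\,e^{-\varepsilon k}$ for all large $k$ and all integers $P\neq0$.
\end{theorem}

\begin{proof}
If $|P|\geq2|\xi u_k|$, then $|\xi u_k-P|\geq[P]_\Pi/2$, which suffices. So assume that $|P|<2|\xi u_k|$. For large $k$ we can write
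$$\xi u_k=\sum_{j\in J}\lambda_j\,\gamma_j\,k^{e_j}\vartheta_j^k,$$
where $J$ is finite, $e_j\in\bN$, and $\gamma_j$, $\vartheta_j$, $e^{\lambda_j}$ are non-zero algebraic numbers. Let $F\subset\bC$ be a Galois number field containing these numbers, so that each $\iota_v$ is an element of $\Gal(F/\bQ)$. Enlarging $\Pi$ only strengthens the statement. We may thus assume that the $\gamma_j$ and $\vartheta_j$ are $S$-units, where $S$ is the set of places above $\Pi\cup\{\infty\}$.

We apply Theorem \ref{th:C} with the indices $l$ running over $J\times\Gal(F/\bQ)$, and with
$$x_0=P,\qquad x_{(j,g)}=k^{e_j}\,g(\gamma_j\vartheta_j^k),\qquad\lambda_{v,(j,g)}=\begin{cases}\lambda_j&\text{if }g=\iota_v^{-1},\\0&\text{otherwise,}\end{cases}$$
for archimedean $v$. Then $L_v(x)=P-\xi u_k$ for every such $v$, and so
$$\prod_{v\in S}|L_v(x)|_v^{d_v}=\frac{|P-\xi u_k|}{[P]_\Pi}.$$
Moreover $N_S(x_{(j,g)})\leq k^{e_j}$, and $H(x)\leq e^{Ck}$ for a constant $C>0$ independent of $k$ and $P$. Theorem \ref{th:C}, with $\varepsilon/(2C)$ in place of $\varepsilon$, gives
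$$|P-\xi u_k|\geq c\,[P]_\Pi\,k^{-C'}e^{-\varepsilon k/2}$$
for some constants $c,C'>0$. The theorem follows.
\end{proof}

\subsection{Arithmetic consequences}

\begin{theorem}\label{th:B}
Let $\xi\neq0$ be a real logarithmic number. Let $(u_k)$ be a linear recurrence sequence of real algebraic numbers with $\liminf|u_k|^{1/k}>1$.
\begin{enumerate}
\item[(i)] The greatest prime factor of $\lfloor\xi u_k\rfloor$ tends to infinity.
\item[(ii)] Only finitely many $|u_k|$ are denominators of convergents of $\xi$.
\item[(iii)] For every finitely generated subgroup $\Gamma$ of $\overline\bQ^\times$ and every $\varepsilon>0$, there is $c>0$ such that $|\xi-\gamma|\geq cH(\gamma)^{-\varepsilon}$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\delta>0$ such that $|u_k|\geq e^{2\delta k}$ for all large $k$.

(i) Let $\Pi$ be a finite set of primes and put $P=\lfloor\xi u_k\rfloor$. Since $|\xi u_k-P|<1$, Theorem \ref{th:A} gives $[P]_\Pi<e^{\delta k}<|P|$ for large $k$. So $P$ has a prime factor outside $\Pi$.

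(ii) If $|u_k|$ is the denominator of a convergent, then $|\xi u_k-P|<1/|u_k|\leq e^{-2\delta k}$ for some integer $P$. For large $k$ this integer is non-zero, and the inequality contradicts Theorem \ref{th:A}.

(iii) Write $\xi=\sum_l\beta_l\lambda_l$ with all $\beta_l\neq0$. Choose $F\subset\bC$ and $S$ such that the $\beta_l$, the $e^{\lambda_l}$ and the elements of $\Gamma$ are $S$-units of $F$. Let $v_0$ be the place given by the inclusion $\iota_{v_0}:F\subset\bC$. Take $\lambda_{v_0,l}=\lambda_l$, and $\lambda_{v,l}=0$ for $v\neq v_0$. For $x=(\gamma,\beta_1,\dots,\beta_n)$, the product formula gives
$$\Phi(x)=\bigl(|\gamma-\xi|/|\gamma|\bigr)^{d_{v_0}}.$$
The ratio $H(x)/H(\gamma)$ is bounded. If $|\gamma|\geq|\xi|/2$, the claim follows from Theorem \ref{th:C}. Otherwise $|\xi-\gamma|>|\xi|/2$.
\end{proof}

\end{document}
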